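# ON THE SATURATION CONJECTURE IN TYPE $E_7$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spherical Hecke ring of type $E_7$ is saturated outside two explicit families of singular weights. We deduce saturation of tensor products for a large class of triples, including all those in which one weight is a multiple of the highest root.

## §0. Introduction

Let $\Phi$ be a simply laced root system of rank $r$ in a Euclidean space $\mathfrak a$, with roots of squared length $2$. Let $W$, $Q$, $P$ and $\mathfrak g$ be its Weyl group, root lattice, weight lattice and complex Lie algebra. We identify weights with coweights and number the fundamental weights $\omega_i$ as in Bourbaki. The highest root is $\theta$, and $V(\lambda)$ is the irreducible module of highest weight $\lambda$.

A triple $x=(\lambda_1,\lambda_2,\lambda_3)$ of dominant weights *has invariants* if $V(\lambda_1)\otimes V(\lambda_2)\otimes V(\lambda_3)$ contains a nonzero invariant. It is *admissible* if $\sum\lambda_j\in Q$ and some positive multiple of $x$ has invariants. The last condition means that there are Hermitian elements $A_j\in\mathfrak g$, conjugate to $\lambda_j$, with zero sum.

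We call $x$ *triangular* if the Euclidean building of type $\Phi$ contains a triangle with special vertices and side lengths $\lambda_j$. Equivalently, the corresponding structure constant of the spherical Hecke ring is nonzero. By [KLM],
$$\text{has invariants}\ \Longrightarrow\ \text{triangular}\ \Longrightarrow\ \text{admissible}.$$

The saturation conjecture of Kapovich and Millson [KM1] says that both arrows can be reversed. It holds in type $A$ [KT], in types $D_4$, $D_5$, $D_6$ [KKM], [Ki], and in all types $D$ [OA]. For $E_7$ and admissible $x$, it is known that $12x$ is triangular [KLM] and that $144x$ has invariants [KM2]. Sums of minuscule weights are treated in [Ha].

Let $\Psi\subset\Phi$ be a root subsystem. A *$\Psi$-solution* of $x$ is a triple $\lambda'_j\in W\lambda_j$ for which Hermitian elements with zero sum can be found in the reductive subalgebra with roots $\Psi$, conjugate there to the $\lambda_j'$.

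A triple of type $E_7$ is *exceptional* if it has a $\Psi$-solution of one of two kinds.

**(a)** $\Psi=2A_3+A_1$, and no $\lambda'_j$ vanishes on $A_1$. On a four-dimensional module of one factor $A_3$, each $\lambda'_j$ has eigenvalue multiplicities $(2,1,1)$. The three double eigenvalues have sum $3/4$.

**(b)** $\Psi=A_5+A_2$. On a six-dimensional module of $A_5$, two of the $\lambda'_j$ have multiplicities $(3,1,1,1)$, and the third has $(3,1,1,1)$ or $(3,2,1)$. The three triple eigenvalues have sum $2/3$ or $5/3$.

In particular, all three weights of an exceptional triple are singular, and the triple satisfies one of finitely many inhomogeneous linear equations.

**Theorem 1.** *In type $E_7$, every admissible triple that is not exceptional is triangular. In type $E_6$, every admissible triple is triangular.*

**Theorem 2.** *Let $x$ be as in Theorem 1. In type $E_7$, suppose also that $\omega_4$ has coefficient zero in at least one $\lambda_j$. Then $x$ has invariants.*

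A root of $E_7$ cannot have the multiplicities in (b). If it has multiplicities $(2,1,1)$ on a factor $A_3$, then it belongs to that factor and vanishes on $A_1$. So no exceptional triple contains a multiple of $\theta=\omega_1$, and we obtain the following.

**Theorem 3.** *In type $E_7$, let $\lambda-\nu\in Q$ and $n\ge0$. If $V(N\nu)$ occurs in $V(N\lambda)\otimes V(Nn\theta)$ for some $N>0$, then $V(\nu)$ occurs in $V(\lambda)\otimes V(n\theta)$.*

These results fall short of the full conjecture for $E_7$. We do not decide the exceptional triples, we do not remove the restriction on $\omega_4$ in Theorem 2, and we prove nothing about $E_8$. Type $E_6$ is included because the induction needs it.

A counterexample has $\Psi$-solutions whose root lattices have index $2$, $3$ or $4$ in $Q$. We treat index $2$ with folded paths in §1. The ideas of maximizing an area, adding one fold and continuing through rank two reorderings come from [OA]. The use of a linear flow to reduce traces in a Hecke algebra follows [HN]. Indices $3$ and $4$ are treated with connections on the projective line in §2. The cases are checked in §3, and Theorem 2 is proved in §4.

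## §1. Folded Triangles

In §§1–3, $\Phi$ is $E_6$ or $E_7$, and $x$ is admissible, not exceptional and not triangular. We seek a contradiction. We treat $E_6$ first, so admissible triples are triangular for all proper subsystems.

### 1.1. Reduction Lemma

Let $Q_\Psi$ be the lattice generated by $\Psi$.

**Reduction Lemma.** *If $(\lambda_j')$ is a $\Psi$-solution and $\Psi\ne\Phi$, then $\Psi$ has rank $r$ and $\sum\lambda'_j$ generates $Q/Q_\Psi$.*

*Proof.* The building of a subsystem embeds in the building of $\Phi$. Hence $\sum\lambda'_j\notin Q_{\Psi'}$ for every proper $\Psi'\supset\Psi$.

If $\Psi$ has smaller rank, this fails for $\Psi'=\Phi\cap\mathbb R\Psi$. If the sum is not a generator, some character of $Q/Q_\Psi$ of prime order kills it. By the Borel–de Siebenthal theorem, the kernel of this character in $Q$ is the lattice of a proper subsystem. ∎

This leaves six subsystems:

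| Index | In $E_6$ | In $E_7$ |
|---|---|---|
| 2 | $A_5+A_1$ | $D_6+A_1,\ A_7$ |
| 3 | $3A_2$ | $A_5+A_2$ |
| 4 | | $2A_3+A_1$ |

The common centralizer of Hermitian elements $A_j$ with zero sum is reductive. It is also the stabilizer of the three flags that they define. By the lemma it contains no torus, so it is finite.

### 1.2. Paths

A *path* for a real triple $(\lambda_j)$ is a piecewise linear map $\pi:[0,1]\to\mathfrak a$ with $\pi(0)\in W\lambda_1$, initial velocity $\mu\in W\lambda_2$ and $\pi(1)\in-W\lambda_3$. Its velocity changes at *folds*, at times $0\le t_1\le\dots\le t_k\le1$. At the $i$-th fold the velocity $u$ is replaced by $s_{\beta_i}u$, where $\beta_i$ is a root and
$$n_i=(\pi(t_i),\beta_i)\ge0,\qquad c_i=-(u,\beta_i)\ge0.$$
We call $n_i$ the *level* of the fold. Put $w=s_{\beta_k}\cdots s_{\beta_1}$ and $\beta'_i=s_{\beta_k}\cdots s_{\beta_{i+1}}\beta_i$. Then
$$\pi(1)=w(\pi(0)+\mu)+y,\qquad y=\sum n_i\beta_i'.\tag{1}$$
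For a path for $x$ we have $y\in Q$.

A fold is *idle* if $t_i\in\{0,1\}$, $c_i=0$ or $n_i=0$. Idle folds can be deleted; in the last case one reflects the rest of the path.

By [KM2], an integral triple is triangular if it has a path with integer levels. Apply this to the subsystem $\Psi$ generated by the $\beta_i$, after rational approximation and dilation. It shows that every path gives a $\Psi$-solution. For $x$, the sum of this solution is $-y$ modulo $Q_\Psi$. In particular, a path for $x$ has at least $r$ folds that are not idle.

Put $\mathcal A(\pi)=\int_0^1|\pi|^2$. If the fold times vary as $t_i+t\delta_i$, then
$$\frac{d\mathcal A}{dt}=2\int(\pi,\partial_t\pi),\qquad
\frac{d^2\mathcal A}{dt^2}=2\int|\partial_t\pi|^2+2\sum c_in_i\delta_i^2.\tag{2}$$

### 1.3. Traces

Consider the Hecke algebra of $W\ltimes Q$ with $T_s^2=\xi T_s+1$. Let $\tau$ be its trace, the coefficient of $1$.

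A *line* with monodromy $\gamma$ is a sequence $v=(v_j)_{j\in\mathbb Z}$ in $\mathfrak a$ with $v_{j+3}=\gamma v_j$. Its sides are $e_j=v_j-v_{j-1}$. If $\gamma\in W\ltimes Q$ and the vertices lie in open alcoves, put
$$\tau(v)=\tau(T_{w_1}T_{w_2}T_{w_3})\in\mathbb N[\xi],$$
where $w_j$ is the relative position of the alcoves of $v_{j-1}$ and $v_j$.

Expand the product along the segment $[v_1,v_2]$. The coefficient of $\xi^k$ counts the ways to fold this segment $k$ times away from $v_0$, along affine walls whose reflections have product $\gamma^{-1}$. With $v_0$ as origin, these are paths for $(e_1,e_2,e_3)$. A triple is triangular exactly when $\tau\ne0$ for some small perturbation of a line with vertices in $P$ and those side lengths.

Let $v_0$ cross one wall, with reflection $\sigma$, to the side containing $v_{-1}$. The quadratic relation gives
$$\tau(v_{\rm old})=
\begin{cases}\tau(v_{\rm new})&\text{if $v_1$ is on the old side,}\\
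\tau(v_{\rm new})+\xi\,\tau(v^\flat)&\text{if $v_1$ is on the new side.}\end{cases}\tag{3}$$
Here $v^\flat$ has the old vertices $v_0,v_1,v_2$ and monodromy $\gamma\sigma$. The same rule holds at the other vertices. All of this also applies to a finite reflection group with any centre.

### 1.4. Index Two

**Proposition 1.** *Suppose that every proper $\Psi$ admitting a solution of $x$ has index $2$. Then there is such a $\Psi$, with a solution $(\lambda'_j)$, for which*
$$M\le m_1+m_2+m_3.$$
*Here $2M=|\Phi\setminus\Psi|$, and $2m_j$ is the number of roots in $\Phi\setminus\Psi$ orthogonal to $\lambda_j'$.*

*Proof.* **Step 1: a path with $r$ folds.** Some multiple of $x$ is triangular. By 1.3, there are open sets of triples arbitrarily near $x$ that have paths. Choose a generic triple in such a set and maximize $\mathcal A$ among its paths. The maximum exists because the number of folds that are not idle is bounded. Delete idle folds and group simultaneous ones.

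The jumps of the velocity at the different groups are linearly independent. Otherwise we could shift their times in two opposite directions with fixed endpoints, contrary to (2). By genericity there are exactly $r$ groups, and they occur at regular points.

Each group can be replaced by one fold. Indeed, its product $u$ lowers the velocity in the Bruhat order defined by the point where it occurs. Translate the walls through that point by a small generic vector $\pm\varepsilon a$. Since $R$-polynomials of Bruhat intervals are nonzero, there is a sequence of folds along the translated walls with product $u$; see [Dy]. The endpoint moves by $\pm\varepsilon(1-u)a$, which we compensate by shifting the $r$ times. If $u$ is not a reflection, the two variations are nontrivial. Their first order effects on $\mathcal A$ are opposite, and their second order effects are positive by (2). This contradicts maximality.

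The resulting path has two further properties.

(i) *It crosses no wall $\beta^\perp$ twice.* Otherwise, replace two successive crossings by folds at a small positive level and reflect the piece between them. This increases $\mathcal A$.

(ii) *No fold root is a sum $\alpha+\alpha'$ of roots that are both positive on the position and negative on the incoming velocity.* Otherwise, replace the fold by three nearby folds along $\alpha,\alpha',\alpha$. This adds to $\pi$ a small tent function times $\alpha$, and increases $\mathcal A$.

Let the generic triple tend to $x$, keeping the combinatorial type fixed. The limit is a path for $x$ with $r$ independent roots. They generate a proper subsystem $\Psi$, since otherwise (1) gives integer levels. So $\Psi$ has index $2$. Put $R=\Phi\setminus\Psi$.

**Step 2: a count.** On the generic path, call a pair $\pm\beta\in R$ *outgoing* if $|(\pi,\beta)|$ is increasing. The number of outgoing pairs grows by one whenever a wall $\beta^\perp$, $\beta\in R$, is crossed.

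A fold along $\beta_i$ exchanges the derivatives of $(\pi,\beta)$ and $(\pi,\beta+\beta_i)$ when $(\beta,\beta_i)=-1$. This changes the count only if $\alpha=-\beta$ and $\alpha'=\beta+\beta_i$ violate (ii). Hence
$$M=\#\{\text{outgoing at }0\}+\#\{\text{crossings}\}+\#\{\text{not outgoing at }1\}.\tag{4}$$

Associate to the path the line with $v_0=0$, $v_1=\pi(0)$, $v_2=\pi(0)+\mu$ and $\gamma^{-1}(a)=wa+y$. Let $g=w^{-1}$, so that $e_{j+3}=ge_j$. Consider the sequences $\bigl((e_j,\beta)\bigr)_{j\in\mathbb Z}$ for $\beta\in R$, and count positions modulo $(j,\beta)\sim(j+3,g\beta)$. By (i), equation (4) says that exactly $2M$ pairs of adjacent entries have the same sign.

In the limit, $2(m_1+m_2+m_3)$ entries become zero. Suppose that the nonzero entries of every limit sequence alternate in sign. A run of $z$ zeros between opposite signs accounts for at most $z$ of our pairs. The same bound holds, per period, for a sequence of zeros. This gives $M\le\sum m_j$.

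It remains to exclude the other possibility. After shifting indices and translating, it says that the limit line has $v_0=0$ and that, for some $\beta\in R$,
$$(e_1,\beta)>0,\quad\text{and the first nonzero number among }(e_0,\beta),(e_{-1},\beta),\dots\text{ is positive.}\tag{5}$$

**Step 3: adding one fold.** Consider generic lines near the limit whose monodromy has linear part $g$. Take their traces in the Hecke algebra of $W_\Psi$, centred at the fixed point of the monodromy. The coefficient of $\xi^r$ is the same for all these lines. Indeed, by (3), a change would give paths with $r-1$ folds for triples tending to $x$. By Step 1, this coefficient is nonzero.

Let $v'$ be the line with the same $v_0,v_1,v_2$ as the limit and with monodromy $\gamma s_\beta$. Its side lengths are still $x$. Its sides satisfy $e'_j=s_\beta g^{-1}e'_{j+3}$. By descending induction from $j=0$, we have $e'_j=e_j$ as long as $(e_j,\beta)=0$. At the first index where this pairing is nonzero, $e_j'=s_\beta e_j$. So the first nonzero number among $(e'_0,\beta),(e'_{-1},\beta),\dots$ is negative.

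Run the flow $\dot v'_j=v'_{j-1}-v'_j$. It preserves the monodromy, and
$$e'_j(t)=e^{-t}\sum_{k\ge0}\frac{t^k}{k!}\,e'_{j-k}.$$
For small $t>0$ we have $(e'_0(t),\beta)<0<(e'_1(t),\beta)$. Thus $(v'_0(t),\beta)$ increases, and both neighbours of $v_0'(t)$ have larger $\beta$-coordinate.

Fix a short time interval, multiply by a large odd integer $N$, and perturb the initial vertices generically. Every wall crossing is of the kind in (3). One of them is a crossing by $v'_0$ of a wall $(\,\cdot\,,\beta)=k$, with $k$ odd and both neighbours on the new side.

The corresponding line $v^\flat$ has linear part $g$. Its translation part is congruent to $N(e_1+e_2+e_3)+k\beta$ modulo $Q_\Psi$, and therefore lies in $Q_\Psi$. By (1), applied to the $r$ independent roots, the $\Psi$-walls through its fixed point have integer levels. Also, $v^\flat/N$ is near the limit line. Hence $\tau(v^\flat)$ contains $\xi^r$, and the initial trace contains $\xi^{r+1}$.

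After dividing by $N$, we have paths with $r+1$ distinct interior folds, for triples tending to $x$, whose levels tend to numbers in $\frac1N\mathbb Z$. Their roots generate $Q$. Otherwise the limit would give a solution of index $2$ whose sum is killed by the odd number $N$.

**Step 4: reaching integer levels.** Perturb one of these paths generically. Keep $\pi(0)$, $\mu$, $w$ and $y$ fixed, and move the levels along the line $\sum n_i\beta'_i=y$. By genericity, only one degeneration occurs at a time: either a fold becomes idle, or two adjacent folds collide.

A collision takes place in a subsystem $2A_1$ or $A_2$. There are exactly two decreasing chains of two reflections with the given ends. Their intermediate velocities lie on opposite sides of the segment joining those ends. So the deformation continues with the other chain. The levels change by a unimodular linear substitution.

By (2), $\mathcal A$ is strictly convex along the deformation, which therefore has no closed loop. Each sequence of roots contributes at most one interval. Thus both directions end at an idle fold.

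Pass to the limit at $x$. We get paths depending on $t\in[t_-,t_+]$, where $t$ is normalized so that integer levels correspond to $t\in\mathbb Z$. The starting value lies in $\frac1N\mathbb Z$.

At each end, the idle fold has time $0$ or $1$, or level $0$, so its level is an integer. The other $r$ roots generate a lattice of index at most $2$. By (1), $t_\pm\in\frac12\mathbb Z$. Since $N$ is odd, $[t_-,t_+]$ contains an integer. Then $x$ is triangular, so (5) is impossible. ∎

## §2. Bundles on the Projective Line

Let $G$ be the adjoint group. Fix three points $z_j\in\mathbb P^1$, and put $D=\sum z_j$ and $K=\Omega^1_{\mathbb P^1}$. Then $K(D)\simeq\mathcal O(1)$.

For $F=(g_jP_{\lambda_j})$ in $X=\prod G/P_{\lambda_j}$, let $E_F$ be the modification of the trivial bundle with frame $g_j(z-z_j)^{-\lambda_j}$ at $z_j$. The trivial connection becomes a logarithmic connection $\nabla$ on $E_F$, with semisimple residues $R_j$.

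Since $\sum\lambda_j\in Q$, the bundle $E_F$ is topologically trivial. The nontrivial bundles in this component of the moduli stack form the theta divisor. Its line bundle has level one, and so pulls back to the Borel–Weil line bundle of weight $x$ on $X$; see [Zh]. If some $E_F$ were trivial, the theta divisor would give an invariant of weight $x$. Therefore no $E_F$ is trivial.

### 2.1. Kostant Theorem

Call a family of connections on a disc, depending on $s$, *polynomial* if it has a $G$-valued fundamental solution whose entries are Laurent polynomials in a fractional power of $s$.

**Growth Lemma.** *Fix a rational grading of $\mathfrak g$. Let $\partial_z+f+\sum s^{a_i}A_i(z)$ be polynomial, where $f$ has degree $-1$ and $A_i$ has degree $k_i$. Suppose that $\kappa>0$ is rational and $a_i\le\kappa(k_i+1)$ for all $i$. Then the sum of $f$ and the $A_i$ for which equality holds is nilpotent.*

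*Proof.* Conjugation by a power of $s$ in the grading torus gives $\partial_z+s^\kappa(A+o(1))$, where $A$ is the indicated sum. This operator is $Y\partial_zY^{-1}$, with $Y^{\pm1}$ of polynomial growth. So its $n$-th power, divided by $s^{n\kappa}$, tends to zero when $n$ is large. The limit is $A^n$. ∎

We use two facts from [Ko1], [Ko2].

**(K1)** A sum of nonzero root vectors corresponding to the nodes of an extended Dynkin diagram is not nilpotent.

**(K2)** Let $f$ be a principal nilpotent of height $-1$, and let $A$ be homogeneous of positive height. If $f+A$ is nilpotent, then $A\in[f,\mathfrak g]$.

### 2.2. Flows

Suppose that some $E=E_F$ has splitting type $\theta$. By semicontinuity, this is the type on a dense open set $X^\circ$.

Fix a splitting $\operatorname{ad}E=\bigoplus_{k=-2}^2\mathfrak g_k\otimes\mathcal O(k)$. The space $H^0(\operatorname{ad}E\otimes K)$ is spanned by one element $\varphi$. The component of $\nabla$ of negative degree is a constant $B\in\mathfrak g_{-1}$.

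Let $q$ be the quartic relative invariant on $\mathfrak g_{-1}$. Put $B^\sharp=dq(B)\in\mathfrak g_1$, regarded as a section of $\operatorname{ad}E(-1)$. If $q(B)=0$, invariance of $q$ gives $[B,B^\sharp]=0$. In that case there is a form
$$\zeta_j\in H^0(\operatorname{ad}E\otimes K(z_j))$$
with residue $[R_j,B^\sharp]$. It is unique modulo $\varphi$.

**Proposition 2.** (A) *The family $\nabla+s\varphi$ is polynomial, and $q(B)=0$.*

(B) *If $[[R_j,B^\sharp],B^\sharp]=0$, then $\nabla+s\zeta_j$ and $\nabla+\zeta_j+s\varphi$ are polynomial.*

*Proof.* Let $\mathcal Y$ be the smooth variety of pairs $(F',h)$, where $F'\in X^\circ$ and $h:E\to E_{F'}$ is an isomorphism. Each point of $\mathcal Y$ gives a connection on $E$ with trivial monodromy.

In the flat frame, a tangent vector to $\mathcal Y$ is a rational function $Y:\mathbb P^1\to\mathfrak g$, regular off $D$, such that $Y-c_i$ is a section of $\operatorname{ad}E_{F'}$ near $z_i$ for some constants $c_i$. All triples $(c_i)$ occur. The variation of the connection is $dY$.

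Conversely, let a section of $\operatorname{ad}E_{F'}\otimes K(D)$ have zero residues in the flat frame. Its primitive is such a function $Y$, as one sees on root components. So a holomorphic field of such forms lifts to $\mathcal Y$, and its flow preserves trivial monodromy.

The residue theorem for $\langle\varphi,Y\rangle$ gives $\sum\langle\operatorname{Res}_{z_i}\varphi,c_i\rangle=0$. Thus the flat residues of $\varphi$ vanish everywhere on $\mathcal Y$. Hence $\nabla+s\varphi$ has trivial monodromy for small $s$, and so for all $s$.

Normalize its fundamental solution at an ordinary point $z_0$. The entries are entire in $s$ and rational in $z$, with poles of bounded order. The coefficient of $s^k$ vanishes to order $k$ at $z_0$, so it is zero for large $k$. Thus the family is polynomial.

By the Growth Lemma, $B+\varphi$ is nilpotent. If $q(B)\ne0$, then $B$ is conjugate to a sum of four orthogonal root vectors, which together with $\varphi$ form $\widetilde D_4$. This contradicts (K1) and proves (A).

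Now differentiate $q(B)=0$ on $\mathcal Y$. We get $\langle B^\sharp,[R_j,(Y-c_j)(z_j)]\rangle=0$. The residue theorem for $\langle\zeta_j,Y\rangle$ then shows that $\zeta_j$ also has zero flat residues. Under the hypothesis of (B), the field $\zeta_j$ is constant modulo $\varphi$ on the plane $\nabla+\langle\zeta_j,\varphi\rangle$. So every connection in this plane has trivial monodromy. The eigenvalues of the residues are constant there, and the preceding argument gives polynomiality. ∎

### 2.3. Eisenbud–Harris Theorem

Let $V$ be a vector space with three general flags carrying integer weights, and let $E_V$ be the modified bundle. A subspace $S\subset V$ defines a $\nabla$-invariant subbundle. Its degree $\deg S$ is the sum of the induced weights. By a *section* we mean an element of $H^0(E_V(-1))$. Its *span* is the subspace of $V$ spanned by its values.

Schubert conditions imposed on a space of polynomials by vanishing orders at distinct points intersect properly [EH]. We apply this to the space of components of a section.

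Suppose that, for general flags, there is a $\delta$-dimensional family of sections whose spans $S$ have a fixed Schubert position. Let $d$ be the dimension of the variety of subspaces in that position. Suppose also that the sections satisfy local conditions of total codimension $c$, defined by vanishing orders and their position relative to the flags. Counting pairs of flags and sections gives
$$\delta\le d+\deg S-c.\tag{6}$$
A condition at a moving point counts one less. We call the contribution of a condition to $c$ its *cost*.

**Proposition 3.** $h^0(E_V(-1))=\max_{S\subset V}\deg S$.

*Proof.* This is Schofield's argument [Sc]. Riemann–Roch gives one inequality. Let a general nonzero section $w$ have span $S$. Then $h^0\le d+\deg S$ by (6).

For any flags of the induced type on $V/S$, the filtered maps $S\to V/S$ form a space of dimension at least $d$. Applying them to $w$ gives $d$ independent sections. By induction, general flags on $V/S$ admit a subspace of degree at least $d$. This is a closed condition, so it holds for the actual flags. The preimage of that subspace has degree at least $h^0$. ∎

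Suppose that the flags are stable, so that proper subspaces have smaller slope than $V$. Let $\dim V=n$ and $\deg V=k$, with $0<k<n$. Proposition 3, applied to $E_V$ and its twists, gives
$$E_V=\mathcal O(1)^k\oplus\mathcal O^{n-k}.$$
Write $U=\mathcal O(1)^k$. Stability also implies that the dimensions of the three flag varieties have sum at least $n^2-1$.

**Proposition 4.** (A) *If $k=1$ and $n\le4$, then $U$ spans $V$, unless $n=4$ and the traceless weights on $V$ are as in* (a).

(B) *If $k=2$ and $n=6$, then $U$ spans $V$, unless the traceless weights are as in* (b).

*Proof.* Let $S\ne V$ be the span of $U$. Since $K(D)=\mathcal O(1)$, each successive derivative lowers the degree of a graded line by at most one.

We need a remark on hyperplanes. Those in a given position form an open subset of a linear space $\mathbb P^d$. Let $l_j$ be the multiplicity in $V$ of the weight of the quotient line at $z_j$. The position changes, and the degree of the hyperplane increases, on a linear subspace of codimension at most $l_j$. So if the degree is the largest allowed by stability, then $l_j>d$ for all $j$.

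(A) A span of dimension $1$ or $2$ has degree at least $1$, contrary to stability. So $n=4$, $\dim S=3$ and $\deg S=0$. By (6), $d\ge1$, and hence $l_j\ge2$. The traceless weights of the quotient line have sum $3/4$. The dimension bound forces multiplicities $(2,1,1)$.

(B) The map $U\to(E_V/U)\otimes K(D)$ is a nonzero constant matrix.

*Suppose that it has rank $2$.* Stability gives $\dim S=5$ and $\deg S=1$. If $d\ge2$, then all $l_j\ge3$.

If $d\le1$, let $A$ be the intersection of the hyperplanes in $\mathbb P^d$. It has dimension $5-d$ and degree $1-d$, and it carries at least $2-d$ sections. It is the only subspace in its position, so its induced flags are general. Proposition 3 gives a subspace of $A$ of degree at least $2-d$. This contradicts stability.

*Suppose that it has rank $1$.* Then $U$ is generically spanned by $w,w'$ for a section $w$, and $w\wedge\nabla w$ has one zero $z_*$.

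Assume first that $z_*=z_j$. Then $w(z_j)$ lies in an eigenspace of $R_j$, say of dimension $l$. Lower all the other weights at $z_j$ by one. The section $w$ survives, so Proposition 3 gives a subspace whose new degree is positive.

If this subspace is proper, its old degree is $1$ and $R_j$ is scalar on it. It is then a sum of invariant lines, contrary to stability. If it is $V$, then $l\ge5$, so $R_j$ is a scalar plus a map of rank at most one. All the later derivative maps then vanish at $z_j$. This gives $\deg S\ge2$, again a contradiction.

So $z_*$ is an ordinary point, and (6) gives
$$d\ge\dim S-1-\deg S.$$
Stability requires $\dim S\ge4$.

Let $\dim S=4$. Then $\deg S=1$ and $d\ge2$. Every other subspace in this position carries a section that does not span $S$. There are finitely many such sections up to scalars. Each has a span of dimension $3$ and degree $0$. For one such span $S_0$, a general line in $V/S_0$ therefore has degree $1$. This gives $\deg V/S_0\ge3$, which is false.

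Let $\dim S=5$. Put $e=\deg V/S$. Then $1\le e\le3$ and $d\ge e+2$.

- If $e=3$, the quotient line has the largest weight at each point, and no derivative map on $S$ vanishes at a pole. So each $R_j$ has at least five distinct eigenvalues. The largest weight exceeds the mean by at least $5/3$ at each point. But these three differences have sum $8/3$.
- If $e=2$ and some $l_j\le2$, specialize to a hyperplane position with $e=1$ and $d\ge2$.
- In the remaining cases, and after this specialization, all $l_j\ge3$.

The traceless weights of the quotient line have sum $e-1/3$, with $e=1$ or $2$. The dimension bound gives the multiplicities in (b). ∎

## §3. The Six Subsystems

We first exclude indices $3$ and $4$. Here $\Psi$ is a sum of systems of type $A$. By the Reduction Lemma, general flags in each factor are stable.

Choose the standard modules, or their duals, so that the class of $\sum\lambda'_j$ is that of the summand $V_1\otimes V_2\otimes V_3$, or $\Lambda^2V\otimes V_3$, of $\mathfrak g$. By 2.3, the bundle $E_F$ has the type of a root. So 2.2 applies, and $\varphi$ spans the product of the determinants of the subbundles $U$. Since $x$ is not exceptional, each $U$ spans its module.

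### Case 1. $3A_2$ and $2A_3+A_1$

In each factor, take successive derivatives of a local generator of $U$ as a frame. Then $\nabla$ is $\partial_z$ plus a principal nilpotent of $\Psi$ plus terms of nonnegative height. The form $\varphi$ is a highest weight vector. Together these root vectors give the extended diagram of $\Phi$. Proposition 2 and the Growth Lemma contradict (K1).

### Case 2. $A_5+A_2$

Let $c_1,c_2,c_3$ be the frame of derivatives in $V_3$. The rank two bundle $U\subset E_V$ generates two chains of derivatives, of lengths $(5,1)$, $(3,3)$ or $(4,2)$.

For $(5,1)$ we have $U=\langle w,w'\rangle$, and the argument of Case 1 applies. For $(3,3)$, grade by the order of the derivative. The same argument gives the diagram $\widetilde E_6$.

For $(4,2)$, choose a local frame with
$$U=\langle a_1,b_1\rangle,\quad a_2=a_1',\quad b_{i+1}=b_i'\ (i\le3),\quad
a_2'\equiv p\,b_2+p_0\,b_1\pmod{a_1,a_2}.$$
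We omit wedge and tensor signs. The six maps along the chains, together with $\varphi\in\langle a_1b_1c_1\rangle$, form a principal nilpotent $f$ of $E_7$. The corresponding heights are
$$a:\ -\tfrac{15}2,-\tfrac{17}2;\qquad b:\ \tfrac{11}2,\tfrac92,\tfrac72,\tfrac52;\qquad c:\ 1,0,-1.$$

We also use the grading in which the $a_i,b_i,c_i$ have degrees $-2,1,0$. Conjugate so that elements of degree $k$ are multiplied by $s^k$. Then $s\varphi$ becomes $\varphi$. The entries $p,p_0$, of heights $13,14$, acquire the factor $s^3$. The entries from $b_4$ to the $a_i$ acquire $s^{-3}$ and have height at least $-11$. They do not affect the Growth Lemma for $\kappa<3/10$.

The root vector $a_2\mapsto b_2$ is not in $[f,\mathfrak g]$, because the only root vector of height $14$ maps to a combination of both root vectors of height $13$. Taking $\kappa=3/14$, we get $p=0$ from (K2).

The part of degree $4$ has heights $15,16,17$. A gauge transformation $\exp(s^3Z)$, with $Z$ in this part, removes the growing terms of heights $14,15,16$. The component of $Z$ of height $15$ is a nonzero multiple of
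$$p_0\,b_1b_2b_3b_4\,c_2c_3.$$
The remaining term of order $s^3$ has height $17$ and vanishes by (K1).

We now use Proposition 2(B). The element $B$ is a sum of three orthogonal root vectors, and $B^\sharp$ spans $\langle a_1b_1a_2b_2\,c_1c_2\rangle$. The hypothesis of (B) holds, since each term of $[R_j,B^\sharp]$ shares one of the two decomposable tensor factors of $B^\sharp$.

Let $U_1=U+\nabla U$. The induced map
$$\Pi:U_1/U\to(E_V/U_1)\otimes K(D)$$
is a pencil of $2\times2$ matrices of generic rank one. Either its kernel is constant, or its kernel moves and its image is constant.

### Case 2A. The kernel moves

At a general point, $\Pi(z_j)a_2$ is a nonzero multiple of $b_3$. So $\zeta_j$ has a nonzero component along
$$A=a_1b_1b_2b_3\,c_1c_2,$$
which has degree $1$ and height $7$. Its other components have degree $-2$ and height at least $-6$.

Apply the preceding transformations to $\nabla+\zeta_j+s\varphi$. The growing terms are a multiple of $sA$ and terms of order $s$ and height at least $9$. With $\kappa=1/8$, (K2) gives $A\in[f,\mathfrak g]$.

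However, $\operatorname{ad}f$ acts on the four root vectors of height $8$ as follows, with $\epsilon\ne0$:
$$\begin{aligned}
b_1b_3c_3&\mapsto b_2b_3c_3+b_1b_4c_3,&
b_1b_4c_2&\mapsto b_2b_4c_2+b_1b_4c_3,\\
b_2b_4c_1&\mapsto b_3b_4c_1+b_2b_4c_2,&
b_2b_3c_2&\mapsto b_2b_4c_2+b_2b_3c_3+\epsilon A.
\end{aligned}$$
Take the functional equal to $1$ on $b_1b_4c_3$ and $b_3b_4c_1$, to $-1$ on $b_2b_3c_3$ and $b_2b_4c_2$, and to $2/\epsilon$ on $A$. It kills all four images. This is a contradiction.

### Case 2B. The kernel is constant

Now $a_1$ is proportional to a global section $w$. The bundle $\langle w,\nabla w\rangle$ has degree $1$. By stability it is not invariant, so $p_0\ne0$ and $w$ spans $V$. The map
$$\langle w,\nabla w\rangle/\langle w\rangle\longrightarrow
\bigl(\langle U,\nabla w\rangle/\langle w,\nabla w\rangle\bigr)\otimes K(D)$$
has two zeros. By (6), their total cost is at most $1$. An ordinary zero costs at least $3$, so both zeros are at poles.

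At such a pole, $w(z_j)$ lies in a sum of two eigenspaces of $R_j$. Let their eigenvalues be $\rho<\rho'$ and their dimensions $l,l'$. This costs $6-l-l'$. All multiplicities are at most $4$, since $U_1$ has rank $4$.

For a double zero, the next coefficient of $w$ is also constrained, except in the eigenspaces with eigenvalues $\rho-1$ and $\rho'-1$. Outside these, it must lie in the span of the two components of $w(z_j)$. Cost at most $1$ leaves, up to a shift, only the exponents $(0^4,1^2)$ and $(-1,0^4,1)$.

In either case, replace these exponents by zeros. The new bundle has only two poles, so it is a sum of invariant lines.

- In the first case it has degree $4$. The four lines of largest degree have total degree at least $4$, and give a rank four subbundle of $E_V$ of degree at least $2$.
- In the second case it has degree $2$. The two lines of largest degree give a rank two subbundle of $E_V$ of degree at least $1$.

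Both contradict stability.

So the zeros are at different poles. One residue, say $R_1$, has two eigenvalues, and another has $l+l'\ge5$. The dimensions of the three flag varieties are then at most $9,11,15$. Their sum is at least $35$, so $R_1$ has multiplicities $(3,3)$. Hence $U_1(z_1)$ is invariant under the traceless residue, which has trace zero on it. Therefore
$$\zeta_1=a_1b_1a_2b_2\,(u\,c_1c_3+u_0\,c_1c_2)\,dz.$$

If $u\ne0$, the growing term of least height in $\nabla+\zeta_1+s\varphi$ comes from $[Z,\zeta_1]$. It is a nonzero multiple of $s\,b_1b_2c_3$, of height $9$. The images of the three root vectors of height $10$ are, up to scalars,
$$b_1b_2c_3+b_1b_3c_2,\qquad b_1b_3c_2+b_1b_4c_1+b_2b_3c_1,\qquad b_1b_4c_1.$$
Their span does not contain $b_1b_2c_3$. This contradicts (K2), with $\kappa=1/10$.

If $u=0$ and $u_0\ne0$, then $\zeta_1$ is a highest weight vector for the flags of derivatives of $w$ and $c_1$. The argument of Case 1 applies to $\nabla+s\zeta_1$.

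If $u=u_0=0$, then $R_1$ preserves the plane $\langle c_1,R_1c_1\rangle$ at $z_1$ and has trace zero on it. By (6), $c_1(z_1)$ has a nonzero component in every eigenspace. So $R_1$ has multiplicities $(2,1)$ on $V_3$, and its double eigenvalue is zero. A traceless matrix cannot have this spectrum.

Thus only index $2$ occurs, and Proposition 1 applies.

### Case 3. Index two

Take the solution from Proposition 1, with Hermitian elements $A_j$. Let $k_j$ be the number of positive roots of $\Psi$ orthogonal to $\lambda'_j$, and put $d_j=m_j-k_j$.

The stabilizer of the flags is finite. Counting dimensions in the two eigenspaces of the involution defined by $\Psi$, and using Proposition 1, we get
$$\sum m_j=M,\qquad \sum k_j\le|\Psi^+|-r.$$
So $\sum d_j$ is at least $10$, $8$ and $14$ for $A_5+A_1$, $D_6+A_1$ and $A_7$, respectively. No $A_j$ vanishes on a simple factor of $\Psi$.

The involution defines a real form of the centralizer of $\lambda'_j$. The numbers $m_j$ and $d_j$ are sums over its simple factors, whose contributions are listed in §5.

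We use Scott's inequality [St], in its additive form. For a module $L$ whose common kernel under the $A_j$ is $L_0$,
$$\sum\dim\ker A_j|_L\le\dim L+2\dim L_0.\tag{7}$$

### Case 3A. $A_5+A_1$ and $D_6+A_1$

Let $\alpha$ be the root of $A_1$. The roots orthogonal to $\lambda_j'$ have pairing $0$ or $\pm1$ with $\alpha$, so the noncompact factors are Hermitian. Four orthogonal roots with pairing $1$ have sum $2\alpha$, which is not orthogonal to $\lambda'_j$. Hence the total real rank is at most $3$, and $d_j\le3$. This excludes $A_5+A_1$.

For $D_6+A_1$, all $d_j\ge2$ and $\sum m_j=32$. The table gives $m_j\le9$ except for $\mathfrak{su}(3,4)$, where $m_j=12$. So two centralizers are $\mathfrak{su}(3,4)$, and the third is $\mathfrak{su}(2,3)+\mathfrak{su}(1,2)$.

Their compact parts are Levi subsystems of $D_6$ of types $A_2+A_3$, $A_2+A_3$ and $A_2+2A_1$. So the kernels on $\mathbb C^{12}$ have dimensions $6,6,4$. The common kernel has dimension at most $1$, since the centralizer is finite. This contradicts (7).

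### Case 3B. $A_7$

Here $\sum m_j=35$ and $\sum d_j\ge14$. By §5, the triple $(m_j)$ is one of
$$(18,10,7),\quad(18,13,4),\quad(18,12,5),\quad(18,9,8),\quad(13,13,9).$$

The $A_j$ act irreducibly on $\mathbb C^8$. They preserve no symplectic form, since its square would be an element of $\Lambda^4\mathbb C^8\subset\mathfrak g$ commuting with them. So they have no common kernel on the $56$-dimensional module.

The kernels on this module have dimensions $32,20,20,12$ for centralizers $D_6$, $D_5+A_1$, $A_5+A_1$, $A_3+A_2+A_1$. For $4A_1$ the dimension is at least $8$, because the kernel contains, up to conjugacy, the weights $(\pm\alpha_2\pm\alpha_5\pm\alpha_7)/2$. Thus (7) excludes $(18,10,7)$, and also $(18,13,4)$ with third centralizer $4A_1$.

In the other cases, split each spectrum on $\mathbb C^8$ into two quadruples with zero sum. The multiplicities in both quadruples can be taken to be:

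- $(2,2)$ for the factor $\mathfrak{so}(6,6)$;
- $(2,1,1)$ for the factors $\mathfrak{so}(4,6)$ and $\mathfrak{su}(2,3)$;
- $(1^4)$ for the factor $\mathfrak{so}(4,4)$, and for $\mathfrak{su}(1,2)$ together with copies of $\mathfrak{su}(1,1)$.

This writes the dimension vector $\mathbf a$ of the associated star-shaped quiver as $\mathbf b+\mathbf b'$, where both summands satisfy the trace condition. They are roots, of type $(22;211;1^4)$, $(22;1^4;1^4)$ or $(211;211;1^4)$.

Let $\mathsf p$ be one minus the Tits form. Then $\mathsf p(\mathbf a)=21-\sum k_j$. This is $0$ for the first type of splitting and $1$ for the other two. The summands have $\mathsf p=0$ and $\mathsf p=1$, respectively. But an irreducible solution requires $\mathsf p(\mathbf a)>\mathsf p(\mathbf b)+\mathsf p(\mathbf b')$, by Crawley-Boevey's theorem [CB].

This contradiction proves Theorem 1. ∎

## §4. From Triangles to Invariants

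For $\sigma\in W\mu$, let $V_\sigma$ and $V^\sigma$ be the submodules of $V(\mu)$ generated by the extremal vector of weight $\sigma$ under the positive and negative Borel subalgebras. For dominant $\lambda,\lambda'$, call $(\lambda,\lambda';\sigma,\sigma')$ *realized* if $V_\sigma\cap V^{\sigma'}$ has a vector of weight $\lambda'-\lambda$ outside
$$\sum_i f_i^{(\lambda,\alpha_i)+1}V(\mu).$$

All these subspaces are spanned by parts of the global basis [Ka]. So the condition says that there is a Lakshmibai–Seshadri path from $\lambda$ to $\lambda'$ in the dominant chamber, with directions between $\sigma$ and $\sigma'$ in the Bruhat order. It implies that $V(\lambda')$ occurs in $V(\lambda)\otimes V(\mu)$ [Li].

**Comparison Lemma.** *Data realized for a subsystem $\Psi$, with positive roots $\Psi\cap\Phi^+$, are realized for $\Phi$.*

*Proof.* We use the lattice construction [FK], [DL]. In it, $V(\mu)$ is generated by the vector $e^\mu$. The intertwining operator $Y$ gives a functional
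$$\ell(v)=\langle e^{\lambda'},Y(e^\lambda,1)v\rangle.$$
By equivariance, $\ell$ kills every $f_i^{(\lambda,\alpha_i)+1}V(\mu)$. Its restriction to a $\Psi$-module generated by an extremal vector is the analogous functional for $\Psi$. So it suffices to show that, for any simply laced system, $\ell$ is nonzero on $V_\sigma\cap V^{\sigma'}$ whenever the data are realized.

Let $I$ be the injective module over the preprojective algebra with socle $\mu$. Let $\mathcal L_\beta$ be the variety of its submodules of dimension $\beta$, with tautological bundles $\mathcal V_i$. This variety is projective and equidimensional. Its components form the weight $\mu-\beta$ part of the crystal, and $\varepsilon_i$ is the generic multiplicity of the $i$-th simple module in the top [Na], [Sa], [ST].

Let $I_\sigma$ be the extremal submodule of weight $\sigma$. The Demazure crystal consists of the components whose modules lie in $I_\sigma$ [Sv]. Dually, the opposite Demazure crystal consists of those whose modules contain $I_\sigma$.

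Send a top-dimensional cycle $Z$ to the Fock vector
$$\iota(Z)=\int_Z\exp\Bigl(-\sum_{i,k}\frac{\alpha_i(-k)\,p_k(\mathcal V_i^*)}{k}\Bigr)e^{\mu-\beta},$$
where $p_k$ is the power sum of the Chern roots.

Adding the $i$-th simple module is a correspondence cut out in a projective bundle. The projective bundle formula expresses its action as a residue with kernel
$$z^{-(\mu,\alpha_i)}\prod_l\prod_{y}(z-y)^{(\alpha_i,\alpha_l)},$$
where $y$ runs over the Chern roots of $\mathcal V_l^*$. Up to a sign depending on $i$ and $\beta$, this is the vertex operator formula for $f_i$. Since the number of components is the weight multiplicity, $\iota$ identifies the space of cycles with $V(\mu)_{\mu-\beta}$.

The space $V_\sigma$ is spanned by monomials in the $f_i$ along a reduced word, applied to $e^\mu$. Their cycles are supported on submodules of $I_\sigma$. The space $V^{\sigma'}$ is spanned by monomials applied to $e^{\sigma'}$. Their cycles are supported on modules containing $I_{\sigma'}$. By counting dimensions, each of the two spaces is spanned by the corresponding components.

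Realized data therefore give a component $Z$ with $\iota(Z)\in V_\sigma\cap V^{\sigma'}$, whose general module is a quotient of the projective module $J$ with top $\lambda$. Up to a nonzero constant, $\ell(\iota(Z))$ is the Segre number of $\bigoplus\mathcal V_i^{\oplus(\lambda,\alpha_i)}$ on $Z$. The total space of this bundle maps birationally onto a cone in $\operatorname{Hom}(J,I)$. The Segre number is the degree of that cone, so it is positive. ∎

*Proof of Theorem 2.* By [KM2], a triangle gives a Hecke path in the dominant chamber, and Hecke paths are exactly the projections of geodesics in the building. Take as its shape $\mu$ a weight in which $\omega_4$ does not occur, if the type is $E_7$. We prove that the endpoints and the first and last directions of such a path are realized. We use induction on $|\Phi|$, allowing also sums of systems of types $A$ and $D$.

Unfold the path to a geodesic. In an apartment containing it, replace the geodesic by a sequence of fundamental weights, and project again. We get Hecke paths of fundamental shapes. The projected germs of a fixed chamber direction form a decreasing chain in $W$ that bounds the directions of successive pieces [KM2], [GL].

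If each piece is realized, then the corresponding Lakshmibai–Seshadri paths have a common defining chain. Their concatenation lies in the Cartan component, with the required bounds on its directions [LL]. So we may assume that $\mu$ is fundamental. Let $m\le3$ be the coefficient of its node in the highest root.

If $m=1$, there are no interior folds.

If $m=2$, all interior folds occur at time $1/2$. They lie in a proper subsystem with factors of types $A$ and $D$. Apply induction and the Comparison Lemma.

If $m=3$, folds occur at times $1/3$, $1/2$ and $2/3$. At $1/3$ and $2/3$, the possible directions form the orbit of a standard module of type $A$, so one fold suffices. At $1/2$, they form the orbit of $\Lambda^3\mathbb C^6$, of $\Lambda^3\mathbb C^8$ or of a half-spin module of $D_6$. Two comparable weights in these orbits are joined by at most three decreasing reflections: one pairs the coordinates in which they differ. So the path lies in a subsystem of rank at most $5$. Induction and the Comparison Lemma finish the proof. ∎

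## §5. Table

Here $m$ is the number of noncompact positive roots, and $d$ is $m$ minus the number of compact positive roots.

| Simple factor | $m$ | $d$ |
|---|---|---|
| $\mathfrak{su}(a,b)$ | $ab$ | $\frac12\bigl(a+b-(a-b)^2\bigr)$ |
| $\mathfrak{so}(2a,2b)$ | $2ab$ | $a+b-(a-b)^2$ |
| $\mathfrak{so}^*(2a)$ | $\binom a2$ | $0$ |
| $\mathfrak e_6$ | $20,\ 16,\ 0$ | $4,\ -4,\ -36$ |

For the proper Levi subsystems of $E_7$, this gives the following list. It contains all forms with $d\ge4$, and those with $d=3$ and $m\in\{4,8\}$ whose compact part embeds in $A_7$.

| Real form | $m$ | $d$ |
|---|---|---|
| $\mathfrak{so}(6,6)$ | 18 | 6 |
| $\mathfrak{so}(4,6)+\mathfrak{su}(1,1)$ | 13 | 5 |
| $\mathfrak{so}(4,4)+\mathfrak{su}(1,1)$ | 9 | 5 |
| $\mathfrak e_{6(2)}$ | 20 | 4 |
| $\mathfrak{so}(4,6)$ | 12 | 4 |
| $\mathfrak{su}(3,3)+\mathfrak{su}(1,1)$ | 10 | 4 |
| $\mathfrak{so}(4,4)$ | 8 | 4 |
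| $\mathfrak{su}(2,2)+\mathfrak{su}(1,2)+\mathfrak{su}(1,1)$ | 7 | 4 |
| $\mathfrak{su}(2,2)+2\,\mathfrak{su}(1,1)$ | 6 | 4 |
| $\mathfrak{su}(1,2)+3\,\mathfrak{su}(1,1)$ | 5 | 4 |
| $4\,\mathfrak{su}(1,1)$ | 4 | 4 |
| $\mathfrak{su}(2,3)+\mathfrak{su}(1,2)$ | 8 | 3 |
| $\mathfrak{su}(1,2)+2\,\mathfrak{su}(1,1)$ | 4 | 3 |
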